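\documentclass[11pt,letterpaper]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,stmaryrd}
\usepackage[colorlinks]{hyperref}
\usepackage[T2A,OT1]{fontenc}
\DeclareSymbolFont{cyrillic}{T2A}{cmr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrillic}{216}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\fX}{\mathfrak{X}}
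\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cyc}{\varepsilon_{\rm cyc}}
\newcommand{\dBr}[1]{\llbracket#1\rrbracket}
\newcommand{\smat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Generalised Kato classes in higher rank]{Generalised Kato classes on CM elliptic curves of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a CM elliptic curve over a totally real field $F$ with $L(E/F,1)=0$, and let $p$ be a large prime that splits completely in $F$ and in the CM field. To each set $S$ of $r-1$ primes of $F$ above $p$, where $(-1)^r$ is the root number of $E$, we attach a $p$-adic limit of Heegner points $\kappa_S$. We prove a version of Kolyvagin's theorem in rank $r$:
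\[
\kappa_S\neq0\quad\Longrightarrow\quad\dim_{\Q_p}\Sel(F,V_pE)\leq r,
\]
with equality when $S$ is minimal. If the dimension is $r$, we show that $\kappa_S\neq0$ exactly when the Selmer group surjects onto the local points at $S$. For $F=\Q$ and $r=2$ this recovers a theorem of Castella. As applications we obtain explicit bases of Selmer groups, and a necessary and sufficient condition for the finiteness of $\Sha(E/F)[p^\infty]$ in terms of values of Katz $p$-adic $L$-functions. The latter holds in any Mordell--Weil rank, provided that $E$ has enough non-isogenous conjugates, and needs no hypothesis on $p$-adic heights.
\end{abstract}

\maketitle

\section{Introduction}

A non-torsion Heegner point forces a Selmer group to have rank one. Darmon and Rotger \cite{DR} proposed that certain $p$-adic limits of algebraic cycles, their \emph{generalised Kato classes}, should do the same in rank two. For elliptic curves over $\Q$, theorems of this kind were proved by Castella--Hsieh \cite{CH} in the non-CM case and by Castella \cite{Cas} in the CM case. We show here that ranks one and two are the first terms of a sequence: on a CM elliptic curve over a totally real field of degree $d$, there are such classes in every rank $r\leq d+1$.

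Let $F$ be a totally real field of degree $d$, and let $E/F$ be an elliptic curve with CM by an order in an imaginary quadratic field $K_0$. Put $K=FK_0$, and let $p\geq5$ be a prime such that
\begin{equation}\label{eq:H}
\textrm{$p$ splits completely in $K$,\quad $E$ has good reduction above $p$,\quad $p\nmid h_K/h_F$.}\tag{H}
\end{equation}
These assumptions are in force in Theorems~\ref{thm:A}--\ref{thm:C}. Let $P$ be the set of the $d$ primes of $F$ above $p$, and let $\sign(E)$ be the root number of $L(E/F,s)$. For $S\subset P$ put $\sign(S)=(-1)^{|S|}\sign(E)$, and consider the restriction map
\[
\res_S:\Sel(F,V_pE)\rightarrow\bigoplus_{v\in S}E(F_v)\hat\otimes\Q_p\simeq\Q_p^{|S|}.
\]

\subsection{Generalised Kato classes in rank $r$}

Write $V_pE=\Ind_K^F\lambda$. The character $\lambda$ has a CM type $\Sigma$, which selects one prime of $K$ above each $v\in P$. Let $\Sigma_S$ be the CM type that makes the opposite selection at the primes in $S$. If $\sign(S)=-1$, the anticyclotomic twists of $\lambda$ of type $\Sigma_S$ have root number $-1$, and Heegner points provide cohomology classes for them. We interpolate these classes and evaluate at $\lambda$, which for $S\neq\emptyset$ lies outside the geometric range. This gives
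\[
\kappa_S\in\rH^1(F,V_pE)
\]
after a finite extension of the coefficient field, which we omit from the notation.

\begin{thmintro}\label{thm:A}
Suppose $L(E/F,1)=0$. Let $S\subset P$ have sign $-1$, and put $r=|S|+1$. Then
\[
\kappa_S\neq0\quad\Longrightarrow\quad\dim_{\Q_p}\Sel(F,V_pE)\leq r,
\]
and equality holds if $S$ is minimal under inclusion among the sets with $\kappa_S\neq0$. Conversely, suppose $\dim_{\Q_p}\Sel(F,V_pE)=r$. Then $\kappa_S\neq0$ if and only if $\res_S$ is surjective, and in that case $\kappa_S$ spans $\ker(\res_S)\subset\Sel(F,V_pE)$.
\end{thmintro}

For $F=\Q$ and $S=\{p\}$ this is the statement of \cite[Thm.~B]{Cas}, with Heegner points in place of diagonal cycles. For $F=\Q$ and $S=\emptyset$ it is the $p$-converse theorem of Burungale--Tian \cite{BT}.

\subsection{Selmer ranks from $p$-adic $L$-values}

Each CM type has its own Katz $p$-adic $L$-function. For $T\subset P$ of sign $+1$, let $\cL_T(E)$ be the value at $\lambda$ of the one attached to $\Sigma_T$. Then $\cL_\emptyset(E)$ is a nonzero multiple of $L(E/F,1)$, and the other values lie outside the range of interpolation. They turn out to behave like derivatives of order $|T|$.

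\begin{thmintro}\label{thm:B}
For $T\subset P$ of sign $+1$, the following are equivalent:
\begin{itemize}
\item[(i)] $\cL_T(E)\neq0$, and $T$ is minimal under inclusion with this property;
\item[(ii)] $\res_T$ is an isomorphism.
\end{itemize}
When they hold, $\dim_{\Q_p}\Sel(F,V_pE)=|T|$, and the classes $\kappa_{T\smallsetminus\{v\}}$ for $v\in T$ form a basis of $\Sel(F,V_pE)$.
\end{thmintro}

The rank two basis in \cite[Thm.~C]{Cas} requires the finiteness of $\Sha(E/\Q)[p^\infty]$ and hypotheses equivalent to the nonvanishing of two $p$-adic height regulators. Neither is needed here.

\subsection{Application to Shafarevich--Tate groups}

In the usual $p$-adic Birch--Swinnerton-Dyer conjectures, the expected order of vanishing amounts to two assertions: that $\Sha[p^\infty]$ is finite, and that a $p$-adic height pairing is non-degenerate. The second is open in rank at least two, even for CM curves over $\Q$ (see \cite{Ban}). In Theorem~\ref{thm:B} its place is taken by a condition on elliptic logarithms, which transcendence methods can verify.

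\begin{thmintro}\label{thm:C}
Let $r={\rm rank}_\Z E(F)$. Suppose that more than $r(r-1)$ of the $d$ conjugates of $E$ are pairwise non-isogenous over the Galois closure of $K$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $\Sha(E/F)[p^\infty]$ is finite;
\item[(ii)] $\cL_T(E)\neq0$ for some $T\subset P$ of sign $+1$ with $|T|=r$.
\end{itemize}
When they hold, $r=\min\{|T|:\cL_T(E)\neq0\}$, and $E(F)\otimes\Q_p$ has a basis of generalised Kato classes.
\end{thmintro}

\begin{rem}
We do not construct rational points, and we prove nothing about the complex order of vanishing beyond the first derivative. Nor do we get past rank two for curves over $\Q$: after base change to $F$, the map $\res_P$ has rank at most one on $\Sel(\Q,V_pE)$.
\end{rem}

\subsection{The proof, and earlier work}

View the $2^d$ CM types as the vertices of a cube, with signs alternating along the edges. Vertices of sign $+1$ carry Katz $p$-adic $L$-functions, and vertices of sign $-1$ carry Heegner classes. An Euler system argument gives upper bounds for Selmer groups. For lower bounds we have Hsieh's divisibility in the main conjecture for CM fields \cite{HsiehMC}, but for our $\lambda$ its hypotheses hold only at the vertex $\Sigma$. We therefore derive an explicit reciprocity law along each edge from the $p$-adic Waldspurger formula of Liu--Zhang--Zhang \cite{LZZ}, and use it to carry the divisibility to every vertex.

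Several of these ideas have a history. The link between rational points and Katz values outside the range of interpolation is Rubin's \cite{Rubin}, and its proof by Heegner points is due to Bertolini--Darmon--Prasanna \cite{BDP}. Burungale--Disegni \cite{BD} used Heegner points on an auxiliary CM abelian variety over $F$, together with an adjacent CM type. The computation along one edge is the familiar comparison of two main conjectures, as in \cite{Cas}; see \cite{LZ} for the general picture. When $\sign(E)=-1$, our first step follows \cite{BT}. Kolyvagin primes that split in $K$ were introduced by Jetchev--Nekov\'a\v{r}--Skinner.

Selmer ranks above two are also detected, modulo powers of $p$ and with auxiliary primes, by Kolyvagin's derived classes \cite{Kol,Zhang}. The expectation that several primes above $p$ should account for higher rank comes from the plectic conjectures of Nekov\'a\v{r}--Scholl and Fornea--Gehrmann \cite{FG}. Derived Heegner classes on rank two CM curves over $\Q$ are studied in \cite{Cal}.

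\section{$p$-adic $L$-functions}

We fix an isomorphism $\C\simeq\C_p$ and a complex conjugation $\cc\in G_F$. Algebraic Hecke characters are identified with $p$-adic Galois characters, and the cyclotomic character $\cyc$ has Hodge--Tate weight $1$. Coefficients lie in a sufficiently large finite extension $L/\Q_p$ with ring of integers $\sO$, and $\cW$ is the completed maximal unramified extension of $\sO$.

\subsection{Self-dual characters and CM types}

For an ideal $\fc\subset\mathcal{O}_F$, let $K[\fc]$ be the class field attached to $K^\times\mathbb{A}_F^\times(\widehat{\mathcal{O}}_F+\fc\widehat{\mathcal{O}}_K)^\times$, and let $K[\infty]$ be the union of these fields. Let $\Gamma$ be the maximal pro-$p$ quotient of $\Gal(K[p^\infty]/K)$. By \eqref{eq:H}, $\Gamma\simeq\prod_{v\in P}(1+p\Z_p)$. Write $\widehat\Gamma$ for its group of continuous $\C_p^\times$-valued characters. For a prime $w\mid p$ of $K$, let $\eta_w:\Gamma\to1+p\Z_p$ be the algebraic character with Hodge--Tate weight $1$ at $w$, $-1$ at $\bar w$, and $0$ elsewhere.

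A \emph{type} is a set $\Phi$ containing exactly one prime of $K$ above each $v\in P$. For $w\in\Phi$, we let $\Phi^w$ be the type obtained by replacing $w$ with $\bar w$.

A character $\nu$ of $G_K$ is \emph{self-dual} if $\det\Ind_K^F\nu=\cyc$; then $\nu\nu^\cc=\cyc$. If $\nu$ is also algebraic, its \emph{type} is the set of primes where its Hodge--Tate weight is positive. We write $\sign(\nu)$ for its root number and $\widehat L(\nu)$ for the central value of its completed $L$-function. We say that $\nu$ has \emph{weight two} if all its Hodge--Tate weights are $0$ or $1$.

Until the end of \S\ref{subsec:edge}, we allow $\lambda$ to be any self-dual character of weight two, and denote its type by $\Sigma$. Put
\[
\fX=\lambda\cdot\widehat\Gamma,\qquad\lambda_\Phi=\lambda\prod_{w\in\Phi\smallsetminus\Sigma}\eta_w,\qquad\sign(\Phi)=(-1)^{|\Phi\smallsetminus\Sigma|}\sign(\lambda).
\]
Then $\lambda_\Phi\in\fX$ has weight two and type $\Phi$. We regard $\Lambda=\cW\dBr{\Gamma}$ as a ring of functions on $\fX$, and let $R$ be its local ring at $\lambda$. This is a regular local ring containing $1/p$. We write $x\sim y$ if $x\in R^\times y$.

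\begin{lem}\label{lem:sign}
If $\rho\in\widehat\Gamma$ has finite order, then $\sign(\lambda_\Phi\rho)=\sign(\Phi)$. Let $\fq\nmid p$ be a prime inert in $K$ at which $\lambda$ is unramified, and let $\theta$ be a character of $\Gal(K[\fq p^n]/K)$ with $\theta^2$ ramified at $\fq$. Then $\sign(\lambda_\Phi\theta^2)=-\sign(\Phi)$.
\end{lem}

\begin{proof}
Compute with an additive character of $\mathbb{A}_K/(K+\mathbb{A}_F)$. The root number is then a product of signs over the places of $F$, and split places contribute $+1$. At an infinite place the sign changes when $z/|z|$ is replaced by $\bar z/|z|$, and at an inert place it changes with the parity of the conductor exponent \cite[\S\S2--3]{GGP}. At a finite non-split place, an unramified character trivial on the local multiplicative group of $F$ has order at most $2$. So $\rho$ and the $\eta_w$ are trivial at all such places, and $\theta^2$ is trivial at all but $\fq$. Both claims follow.
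\end{proof}

\subsection{Elementary factors}

The formulae we shall compare contain many explicit local constants. Only one property of these constants will matter. A statement about finite order characters $\rho\in\widehat\Gamma$ is said to hold for \emph{deep} $\rho$ if it holds once the conductor exponent $m_v(\rho)$ is large enough for every $v\in P$. The deep characters are Zariski dense.

\begin{defn}
A function $e(\rho)\in\C_p^\times$, defined for deep $\rho$, is \emph{elementary} if for each $\rho'\in\widehat\Gamma$ of finite order $N$ we have $e(\rho\rho')^N=e(\rho)^N$ for deep $\rho$.
\end{defn}

Elementary functions form a group. It contains the constants, the functions $\rho(\gamma)$ for $\gamma\in\Gamma$, and the functions $c^{m_v(\rho)}$. It also contains the local epsilon factors $\varepsilon(\sigma\rho_w^{\pm1})$, for $w\mid p$ and a fixed smooth character $\sigma$ of $K_w^\times$. Indeed, twisting a very ramified character by $\rho'_w$ multiplies its epsilon factor by a value of $\rho'_w$ \cite[Lem.~4.16]{Del}. The letter $e$ will denote an elementary function that may change from one formula to the next.

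\begin{lem}\label{lem:rigid}
Let $Q\in\Frac(\Lambda)$ and $\nu_0\in\fX$. Suppose that $Q(\nu_0\rho)=e(\rho)$ for deep $\rho$ outside a proper Zariski closed set. Then $Q\in\Lambda[1/p]^\times$.
\end{lem}

\begin{proof}
Clearly $Q\neq0$. If $\rho'$ has order $N$, then $Q(\nu\rho')^N=Q(\nu)^N$ on a dense set of $\nu$, hence identically. So the support of the divisor of $Q$ on $\fX$ is stable under translation by all characters of finite order. Every orbit of these translations is Zariski dense, so the support is empty.
\end{proof}

\subsection{Katz $p$-adic $L$-functions}

Let $\Gamma^+$ be the Galois group of the cyclotomic $\Z_p$-extension of $K$, and write $\cW\dBr{\Gamma\times\Gamma^+}=\Lambda\dBr{Y}$. For each type $\Phi$, the construction of Katz \cite{Katz} and Hida--Tilouine \cite{HT} gives an element
\[
\widetilde\cL_\Phi=\cL_\Phi+\cL'_\Phi Y+\cdots\in\Lambda\dBr{Y}.
\]
We take it at the exact prime-to-$p$ conductor of $\lambda$, and use the same symbol $\cL_\Phi$ for all families $\fX$.

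\begin{thm}\label{thm:katz}
The value $\cL_\Sigma(\lambda)$ is a nonzero multiple of $\widehat L(\lambda)$. Moreover:
\begin{itemize}
\item[(i)] Let $w\in\Phi$. For deep $\rho$, $\nu=\lambda_\Phi\rho$, and positive multiples $k$ of $p-1$,
\[
\cL_\Phi(\nu\eta_w^k)=e(\rho)\,\Omega_1^k\,\widehat L(\nu\eta_w^k),\qquad
\cL_{\Phi^w}(\nu\eta_w^{-k})=e(\rho)\,\Omega_2^k\,\widehat L(\nu\eta_w^{-k}),
\]
where the factors $e(\rho)$ and $\Omega_i\in\C_p^\times$ do not depend on $k$.
\item[(ii)] $\cL_\Phi\neq0$ if and only if $\sign(\Phi)=+1$.
\end{itemize}
\end{thm}

\begin{proof}
The first claim and (i) are weak forms of the interpolation formula \cite[Thm.~II]{HT}. The Euler factors at $p$ in that formula are nonzero by purity. For deep $\rho$ they equal $1$, and what remains besides the completed $L$-value is a product of periods, character values and epsilon factors at $p$. If $\sign(\Phi)=-1$, then $\cL_\Phi$ vanishes by interpolation and Lemma~\ref{lem:sign}. If $\sign(\Phi)=+1$, then its $\mu$-invariant is finite by \cite[Thm.~A]{Hsiehmu}, as $p$ is unramified in $F$.
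\end{proof}

\section{Heegner classes}

Throughout this section, $\Phi$ is a type with $\sign(\Phi)=-1$.

\subsection{An auxiliary abelian variety}

Choose $\fq$ and $\theta$ as in Lemma~\ref{lem:sign}; any inert prime of large norm will do. Put
\[
\mu=\lambda_\Phi\theta,\qquad\nu^*=\mu^2\nu^{-1}\quad(\nu\in\fX).
\]
The characters $\nu^*$ run over $\fX\theta^2$. By Lemma~\ref{lem:sign} and Theorem~\ref{thm:katz}(ii), the function $\cL_\Phi$ is nonzero on that family. After multiplying $\theta$ by a finite order character of $\Gamma$, we may therefore assume
\begin{equation}\label{eq:aux}
\cL_\Phi(\lambda^*)\neq0.
\end{equation}
For $\rho\in\widehat\Gamma$ of finite order we use the notation
\[
\chi=\theta^{-1}\rho,\qquad\nu=\mu\chi=\lambda_\Phi\rho,\qquad\nu^*=\mu\chi^{-1}.
\]

The theta series of $\mu$ is a Hilbert cusp form of parallel weight two and trivial central character. Its Rankin--Selberg $L$-function with $\chi$ is the product of the $L$-functions of $\nu$ and $\nu^*$, so it has sign $-1$. The local root numbers, which do not depend on $\rho$, determine a totally definite incoherent quaternion algebra $\mathbb{B}\supset\mathbb{A}_K$. By \cite[Ch.~3]{YZZ}, the associated tower of Shimura curves $X$ parametrises a simple abelian variety $A/F$. For a suitable embedding of $M={\rm End}^0_F(A)$ in $L$, we have
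\[
V_pA\otimes_{M\otimes\Q_p}L=\Ind_K^F\mu,
\]
and $\pi={\rm Hom}^0(X,A)\otimes_ML=\otimes_u\pi_u$ is the Jacquet--Langlands transfer of the theta series. Fix a point $x\in X(K^{\rm ab})$ fixed by $K^\times$. By Shimura's reciprocity law, $f\mapsto f(x)$ is an $\mathbb{A}_{K,f}^\times$-equivariant map $\pi\to A(K[\infty])\otimes_ML$.

At a place $u$ split in $K$, identify $\mathbb{B}_u$ with $M_2(F_u)$ and $K_u$ with the diagonal matrices. We choose $f=\otimes f_u\in\pi$ as follows.
\begin{itemize}
\item If $u$ is non-split, $f_u$ is a nonzero vector on which $K_u^\times$ acts by $\chi_u^{-1}=\theta_u$. It exists by the theorem of Tunnell and Saito, and is spherical for almost all $u$.
\item If $u\nmid p$ is split, $f_u$ is the newvector.
\item If $u\mid p$, then $\mu$ has weight $0$ at one prime above $u$, where it gives a smooth character $\alpha_u:\Q_p^\times\to\sO^\times$. The representation $\pi_u$ is the principal series of $\alpha_u|\cdot|^{1/2}$ and its inverse. In the Kirillov model we take $f_u(y)=|y|\alpha_u(y)\mathbf{1}_{\Z_p}(y)$, so that $U_uf_u=\alpha_u(p)f_u$.
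\end{itemize}
Put $\alpha=\prod_{u\mid p}\alpha_u(p)\in\sO^\times$. After scaling, $f$ is an $\sO$-linear combination of morphisms from $X/\mathbb{A}_{F,f}^\times$ to $A$. Choose $\fc$ prime to $p$ so that these morphisms are invariant under the units of the order of conductor $\fc$ at all places away from $p$. Let $N$ be a finite set of places containing those above $p\fc\infty$ and all those where the data above ramify, and let $G_{K,N}$ be the Galois group of the maximal extension of $K$ unramified outside $N$.

\subsection{Construction of the classes}

Let $\ell\notin N$ be a prime of $F$ that splits as $\fl\bar\fl$ in $K$, with uniformiser $\varpi$. Put
\[
f_n=\prod_{u\mid p}\smat{p^n}{1}{0}{1}_uf,\qquad f_{n,\ell}=\smat{\varpi}{1}{0}{1}_\ell f_n.
\]
For large $n$, the points $f_n(x)$ and $f_{n,\ell}(x)$ are defined over $K[\fc p^n]$ and $K[\fc\ell p^n]$. Let $T_\mu=\sO(\mu)$ be a $G_K$-equivariant quotient of $T_pA\otimes\sO$ belonging to our embedding of $M$. Let $z_n$ and $z_{n,\ell}$ be the $T_\mu$-valued Kummer classes of $\alpha^{-n}f_n(x)$ and $\alpha^{-n}f_{n,\ell}(x)$.

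\begin{prop}\label{prop:ES}
The classes $z_n$ and $z_{n,\ell}$ are compatible under corestriction as $n$ varies. They are unramified outside $N$, and trivial at all primes above $\bar\Phi$. Moreover,
\[
{\rm cor}_{K[\fc\ell p^n]/K[\fc p^n]}(z_{n,\ell})=\bigl(\mu({\rm Fr}_\fl)+\mu({\rm Fr}_{\bar\fl})-{\rm Fr}_\fl-{\rm Fr}_\fl^{-1}\bigr)z_n.
\]
\end{prop}

\begin{proof}
The reduction of $\mu\mu^\cc=\cyc$ is nontrivial, so the reduction of $\mu$ is nontrivial on $G_{K[\infty]}$. The cohomology groups in question are therefore torsion-free, and the relations may be checked in $\pi$. For $a=1+p^nb$ we have
\[
\smat{a}{0}{0}{1}\smat{p^{n+1}}{1}{0}{1}=\smat{p^n}{1}{0}{1}\smat{p}{b}{0}{1}\smat{a}{0}{0}{1},
\]
and the last matrix fixes $f_u$. Summing over $b$ modulo $p$ gives the operator $U_u$, and hence the compatibility in $n$. In the same way, the trace of $f_{n,\ell}$ is $\sum_{a\neq0}\smat{\varpi}{a}{0}{1}f_n$, with $a$ running over the residue field of $\ell$. This is $T_\ell f_n$ minus the translates of $f_n$ by the two uniformisers of $K_\ell$, which gives the last formula.

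Kummer classes are unramified outside $N$. Now let $w\in\bar\Phi$ lie above $v$. The character $\mu$ is potentially unramified at $w$, with infinite image. Hence $\rH^1_f(K',\mu)=0$ for every finite extension $K'/K_w$, and the localisations of our classes lie in $\rH^1(K',T_\mu)_{\rm tors}=\rH^0(K',T_\mu\otimes\Q_p/\Z_p)$. Raising only the $v$-part of the conductor gives a tower of local fields that is totally ramified, with steps of degree $p$. In this tower the finite groups $\rH^0(K',T_\mu\otimes\Q_p/\Z_p)$ stabilise, so corestriction is eventually multiplication by $p$. Our local classes are corestrictions of Kummer classes from every layer, so they vanish.
\end{proof}

By Shapiro's lemma, each continuous character $\psi$ of $\Gal(K[\fc\ell p^\infty]/K)$ with values in a profinite $\sO$-algebra $B$ gives a class $z_\ell[\psi]\in\rH^1(K,B(\mu\psi))$, trivial at $\bar\Phi$. The same holds without $\ell$. In particular, if $\mathbb{T}$ is the universal character of the family $\fX$, we obtain
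\[
z_\Phi\in\rH^1(G_{K,N},\mathbb{T}),
\]
with a specialisation $z_\Phi(\nu)\in\rH^1(K,\nu)$ at every algebraic $\nu\in\fX$. For $\nu=\mu\chi$ with $\chi$ of finite order, this specialisation is the $\mu$-component of the Kummer class of
\[
y_\chi=\alpha^{-n}\sum_{\sigma\in\Gal(K[\fc p^n]/K)}\chi(\sigma)f_n(x)^\sigma\qquad(n\gg0).
\]

\subsection{Explicit reciprocity law}

For $f'\in\pi$, let $P_\chi(f')$ be the average of $\chi(\sigma)f'(x)^\sigma$ over $G_K$. Fix $J\in\mathbb{B}_f^\times$ inducing $\cc$ on $\mathbb{A}_{K,f}$, equal to $\smat{0}{1}{1}{0}$ at split places. Let $\beta(f',\chi)$ be the product over $u$ of Waldspurger's local periods
\[
\int_{K_u^\times/F_u^\times}(tf'_u,Jf'_u)\chi_u(t)\,dt,
\]
each normalised by its local $L$-factors as in \cite{YZZ}. Put $f^\circ=\alpha^{-n}[K[\fc p^n]:K]f_n$, so that $y_\chi=P_\chi(f^\circ)$.

\begin{lem}\label{lem:beta}
The function $\rho\mapsto\beta(f^\circ,\chi)$ is elementary.
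\end{lem}

\begin{proof}
At a non-split place the local period does not depend on $\rho$. It is nonzero because the eigenlines of $f_u$ and $Jf_u$ are dual to each other. At a split place $u=w\bar w$, the local functional equation shows that the period is a constant times
\[
\varepsilon(\tfrac12,\pi_u\otimes\chi_w)\biggl(L(\tfrac12,\pi_u\otimes\chi_w)^{-1}\int f'_u(y)\chi_w(y)\,d^\times y\biggr)^2.
\]
For $u\nmid p$ the character $\chi_w$ is unramified, and we get a nonzero constant times the value of $\rho$ at a fixed element. For $u\mid p$ and deep $\rho$ the $L$-factor is $1$, and the integral for $f_n$ is
\[
(\alpha_u(p)/p)^n\int_{p^{-n}\Z_p}\psi_u(y)\,|y|\,\alpha_u\chi_w(y)\,d^\times y,
\]
where $\psi_u$ is the additive character of the Kirillov model. The last integral is a Gauss sum, hence elementary. The powers $(\alpha_u(p)/p)^n$ cancel against the normalisation of $f^\circ$, since $[K[\fc p^n]:K]$ is a constant times $p^{dn}$.
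\end{proof}

For $w\in\Phi$, let $\log_w$ be the logarithm of $A$ at a place above $w$, with respect to a differential on which $M$ acts through its embedding in $L$.

\begin{thm}[Liu--Zhang--Zhang]\label{thm:LZZ}
Let $w\in\Phi$. For deep $\rho$ there are a continuous function $\mathscr{L}_\rho$ on $\Z_p$ and a constant $\Omega\in\C_p^\times$ such that
\[
\mathscr{L}_\rho(k)=e(\rho)\,\Omega^k\,\widehat L(\nu\eta_w^{-k})\,\widehat L(\nu^*\eta_w^k)
\]
for all positive multiples $k$ of $p-1$, and
\[
\log_w\bigl(P_\chi(f')\bigr)^2=e(\rho)\,\mathscr{L}_\rho(0)\,\beta(f',\chi)
\]
for all $f'\in\pi$. The elementary functions do not depend on $k$ or $f'$.
\end{thm}

\begin{proof}
Take for $\mathscr{L}_\rho(k)$ the value at $\chi\eta_w^{-k}$ of the $p$-adic $L$-function of \cite{LZZ}. The two formulae are the interpolation property and the $p$-adic Waldspurger formula of [\emph{op.\,cit.}, \S1.5 and \S\S3.2--3.3], which allow arbitrary ramification. For deep $\rho$, the factors we have suppressed are constants, periods, and an epsilon factor at the prime below $w$. Since the central character is trivial, the second Heegner point in their formula, taken for the vector $Jf'$, equals the first.
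\end{proof}

We extend scalars on cohomology from $\sO\dBr{\Gamma}$ to $\Lambda$ without changing the notation. Since $K_w=\Q_p$, Kato's $\varepsilon$-isomorphism for rank one modules \cite{Ven} gives a Coleman map
\[
\Col_w:\rH^1(K_w,\mathbb{T})\rightarrow\Frac(\Lambda).
\]
It is an isomorphism onto the local ring at any character that is neither trivial nor cyclotomic on $G_{K_w}$. In particular $\rH^1(K_w,\mathbb{T})\otimes R\simeq R$. At a non-crystalline de Rham character of Hodge--Tate weight $1$, it specialises to the Bloch--Kato logarithm times an epsilon factor. Thus for $w\in\Phi$ and deep $\rho$,
\begin{equation}\label{eq:col}
\Col_w(z_\Phi)(\nu)=e(\rho)\log_w(y_\chi).
\end{equation}

\begin{thm}[Explicit reciprocity law]\label{thm:ERL}
For every $w\in\Phi$ we have $\Col_w(z_\Phi)^2\sim\cL_{\Phi^w}\neq0$.
\end{thm}

\begin{proof}
The function $G(\nu)=\cL_{\Phi^w}(\nu)\cL_\Phi(\nu^*)$ on $\fX$ is nonzero, by Theorem~\ref{thm:katz}(ii) and \eqref{eq:aux}. Fix a deep $\rho$ with $G(\nu)\neq0$. The function $\mathscr{L}_\rho(k)/G(\nu\eta_w^{-k})$ is continuous near $k=0$. By Theorems~\ref{thm:katz}(i) and~\ref{thm:LZZ}, it has the form $e(\rho)\varphi(k)$, where $\varphi(k)=\Omega_0^k$ at positive multiples of $p-1$ for some $\Omega_0\neq0$. Letting $k'\to0$ $p$-adically in $\varphi(k+k')=\varphi(k)\varphi(k')$ gives $\varphi(0)=1$. Hence $\mathscr{L}_\rho(0)=e(\rho)G(\nu)$.

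Combining this with Theorem~\ref{thm:LZZ}, Lemma~\ref{lem:beta} and \eqref{eq:col}, we get $\Col_w(z_\Phi)(\nu)^2=e(\rho)G(\nu)$. By Lemma~\ref{lem:rigid}, $\Col_w(z_\Phi)^2/G$ is a unit in $\Lambda[1/p]$. The second factor of $G$ is a unit in $R$ by \eqref{eq:aux}.
\end{proof}

\section{Selmer groups}

\subsection{Selmer groups attached to types}

Let $\nu$ be self-dual and algebraic. By purity, $\nu$ is neither trivial nor cyclotomic on the decomposition group of any finite place $w$. So $\rH^i(K_w,\nu)=0$ unless $w\mid p$ and $i=1$, in which case it is a line. For a type $\Phi$, put
\[
\Sel_\Phi(\nu)=\ker\Bigl(\rH^1(G_{K,N},\nu)\rightarrow\bigoplus_{w\in\bar\Phi}\rH^1(K_w,\nu)\Bigr).
\]
This does not depend on $N$. If $\nu$ has type $\Phi$, it is the Bloch--Kato Selmer group. The rule $s^\cc(g)=s(\cc g\cc)$ identifies $\Sel_\Phi(\nu)$ with $\Sel_{\bar\Phi}(\nu^\cc)$, which is the dual Selmer group because $\nu^\cc=\nu^{-1}\cyc$.

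\begin{lem}\label{lem:dual}
Let $\Phi,\Psi$ be types, put $I=\Phi\smallsetminus\Psi$, and consider
\[
\res_I:\Sel_\Phi(\nu)\rightarrow\bigoplus_{w\in I}\rH^1(K_w,\nu).
\]
Then $\ker(\res_I)\subset\Sel_\Psi(\nu)$, with equality if $\res_I$ is surjective.
\end{lem}

\begin{proof}
The inclusion is clear. For $s\in\Sel_\Psi(\nu)$ and $s'\in\Sel_\Phi(\nu)$, global reciprocity gives $\sum_{w\in I}\langle s',s^\cc\rangle_w=0$. If $\res_I$ is surjective, then $s^\cc$ is trivial at $I$ by local duality. So $s$ is trivial at $\bar I$, and lies in $\ker(\res_I)$.
\end{proof}

\subsection{The Euler system bound}

\begin{thm}\label{thm:koly}
Suppose $\sign(\Phi)=-1$, and let $\nu\in\fX$ be algebraic. If $z_\Phi(\nu)\neq0$, then it spans $\Sel_\Phi(\nu)$.
\end{thm}

\begin{proof}
Write $\nu=\mu\psi$ and $T=\sO(\nu)$. Let $\kappa:G_{K,N}\to T$ be a cocycle representing $z_\Phi(\nu)$, and suppose that $s\in\Sel_\Phi(\nu)$ is linearly independent from it. After scaling, $s$ is a $T$-valued cocycle whose class is trivial at $\bar\Phi$ and at all places in $N$ away from $p$. Define continuous functions on $G_K$ by
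\[
\Delta=\kappa s^\cc-\kappa^\cc s,\qquad u=\mu^{-1}(\nu^*-1).
\]

\emph{Step 1: choice of a prime.} Let $H=\ker\nu\cap\ker\nu^\cc$. The quotient $G_K/H$ is abelian, and $\nu,\nu^\cc$ are distinct and nontrivial. So $\kappa,s,\kappa^\cc,s^\cc$ restrict to linearly independent homomorphisms $H\to L$. It follows that any coset of an open subgroup of $H$ has Zariski dense image in $L^4$. The inertia group at $\fq$ lies in $H$, and $\nu^*=\theta^2$ is nontrivial on it. Hence there is $\tau\in H$ with $u(\tau)\Delta(\tau)\neq0$.

The Hodge--Tate weights of $\nu$ at $w$ and $\bar w$ differ, so there is $\gamma\in\ker\cyc$ with $\nu(\gamma)$ of infinite order. The elements $\tau\gamma^{j!}$ tend to $\tau$. By the Chebotarev theorem we can approximate them by Frobenius elements $\phi={\rm Fr}_\fl$, with $\ell=\fl\bar\fl\notin N$ split in $K$. Putting $y=\nu(\phi)-1$ and $q=\cyc(\phi)$, we can thus arrange that
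\begin{equation}\label{eq:choice}
y\neq0\textrm{ is arbitrarily small},\qquad q\equiv1\ ({\rm mod}\ y^2),\qquad|u(\phi)\Delta(\phi)|=|u(\tau)\Delta(\tau)|.
\end{equation}

\emph{Step 2: a derivative class.} By \eqref{eq:H}, the $p$-part of $\Gal(K[\ell]/K)$ is isomorphic to $\Z_p/(q-1)$ and is generated by an inertia element $\sigma$ at $\fl$. Let $\xi:\Gal(K[\ell]/K)\to\sO/y^2$ be the homomorphism with $\xi(\sigma)=1$. Consider the class $z_\ell[\psi(1+X\xi)]$ with coefficients in $(\sO/y^2)[X]/(X^2)$. By Proposition~\ref{prop:ES}, modulo $X$ it is $\kappa$ times
\[
\mu(\phi)+q\mu(\phi)^{-1}-\psi(\phi)-\psi(\phi)^{-1}\equiv yu(\phi)\pmod{y^2}.
\]
We may therefore represent it by a cocycle $yu(\phi)\kappa+X\kappa'$. The cocycle relation reads
\begin{equation}\label{eq:cocycle}
\kappa'(gh)\equiv\kappa'(g)+\nu(g)\kappa'(h)+yu(\phi)\nu(g)\xi(g)\kappa(h)\pmod{y^2}.
\end{equation}
In particular $\kappa'$ defines a class in $\rH^1(K,T/y)$, unramified outside $N$ and $\ell$.

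Apply \eqref{eq:cocycle} to the tame relation $\phi\sigma=\sigma^q\phi$. As $\kappa(\sigma)=0$, we obtain $y\kappa'(\sigma)\equiv yu(\phi)\kappa(\phi)$ modulo $y^2$. Do the same at $\bar\fl$ with $\bar\phi=\cc\phi\cc$ and $\bar\sigma=\cc\sigma\cc$, for which $\nu(\bar\phi)\equiv1-y$ and $\xi(\bar\sigma)=-1$. The result is
\begin{equation}\label{eq:fs}
\kappa'(\sigma)\equiv u(\phi)\kappa(\phi),\qquad\kappa'(\bar\sigma)\equiv u(\phi)\kappa^\cc(\phi)\pmod y.
\end{equation}

\emph{Step 3: reciprocity.} The local Tate pairings of $\kappa'$ with $s^\cc$ add up to zero in $\sO/y$. Outside $N$ and $\ell$ both classes are unramified. At the places of $N$ outside $\bar\Phi$, the class $s^\cc$ is trivial. At $w\in\bar\Phi$, Proposition~\ref{prop:ES} shows that $X\kappa'$ is trivial modulo $y$. So the localisation of $\kappa'$ lies in the image of the connecting map from $\rH^0(K_w,T/y)$, and is killed by a nonzero $b\in\sO$ independent of $\ell$ and $y$.

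At $\fl$ and $\bar\fl$ the Galois action modulo $y$ is trivial, and the pairings are $\kappa'(\sigma)s^\cc(\phi)$ and $-\kappa'(\bar\sigma)s(\phi)$, up to a common unit. The sign appears because $\cc$ acts by $-1$ on $\Z_p(1)$. By \eqref{eq:fs} we conclude that $b\,u(\phi)\Delta(\phi)\in y\sO$. For small $y$ this contradicts \eqref{eq:choice}.
\end{proof}

\section{Main conjectures for varying CM types}

\subsection{Changing the type at one prime}\label{subsec:edge}

Let $C_\Phi$ be the mapping fibre of
\[
{\rm R}\Gamma(G_{K,N},\mathbb{T})\rightarrow\bigoplus_{w\in\bar\Phi}{\rm R}\Gamma(K_w,\mathbb{T}).
\]
It is a perfect complex, and its formation commutes with specialisation \cite{NekSC}. Its fibre at an algebraic $\nu$ has cohomology only in degrees $1$ and $2$, namely $\Sel_\Phi(\nu)$ and its dual. From now on we localise at $\lambda$. The local complexes away from $p$ become acyclic, and those at $w\mid p$ become free of rank one in degree $1$. We have
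\begin{equation}\label{eq:min}
C_\Phi\simeq[R^n\xrightarrow{\;B\;}R^n],\qquad n=\dim\Sel_\Phi(\lambda),\qquad B(\lambda)=0.
\end{equation}
Poitou--Tate duality and conjugation by $\cc$ give $C_\Phi\simeq{\rm RHom}(C_\Phi,R)[-3]$. Put $D_\Phi=\det B$.

Suppose $\sign(\Phi)=-1$. By Theorem~\ref{thm:ERL}, the class $z_\Phi\in\rH^1(C_\Phi)$ is nonzero, and so is its specialisation at some algebraic $\nu$. By Theorem~\ref{thm:koly} and semicontinuity, $\rH^1(C_\Phi)=\ker B$ has rank one. It is reflexive, hence free. Choose a generator $g_\Phi$, and define $c_\Phi,t_\Phi\in R$ by
\[
z_\Phi=c_\Phi g_\Phi,\qquad{\rm char}_R\bigl(\rH^2(C_\Phi)_{\rm tors}\bigr)=(t_\Phi).
\]
For an arbitrary type, we put
\[
\delta_\Phi=\begin{cases}D_\Phi/\cL_\Phi&\textrm{if $\sign(\Phi)=+1$,}\\ t_\Phi/c_\Phi^2&\textrm{if $\sign(\Phi)=-1$.}\end{cases}
\]
The anticyclotomic main conjecture for $\Phi$, localised at $\lambda$, is the assertion that $\delta_\Phi\sim1$.

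\begin{prop}\label{prop:edge}
The element $\delta_\Phi\in\Frac(R)$ is nonzero and, up to $R^\times$, independent of $\Phi$.
\end{prop}

\begin{proof}
It suffices to compare $\Phi$ with $\Phi^w$ when $\sign(\Phi)=-1$ and $w\in\Phi$. Put $a=\Col_w(g_\Phi)$. Theorem~\ref{thm:ERL} gives $\cL_{\Phi^w}\sim c_\Phi^2a^2\neq0$, so we must show that $D_{\Phi^w}\sim t_\Phi a^2$. We check this after localising at a height one prime of $R$.

Let $C^-$ (resp. $C^+$) be the variant of $C_\Phi$ with the strict (resp. relaxed) condition at both $w$ and $\bar w$. These two complexes are dual to each other. As $a\neq0$, we have $\rH^1(C^-)=0$ and an exact sequence
\[
0\rightarrow R/a\rightarrow\rH^2(C^-)\rightarrow\rH^2(C_\Phi)\rightarrow0.
\]
So $\rH^2(C^-)$ has rank one, and its torsion has length ${\rm ord}(at_\Phi)$. By duality, $\rH^1(C^+)$ has rank one and $\rH^2(C^+)$ has length ${\rm ord}(at_\Phi)$. The quotient $\rH^1(C^+)/\rH^1(C_\Phi)$ is torsion and embeds in the free module $\rH^1(K_{\bar w},\mathbb{T})$, so it is zero. Comparing $C_{\Phi^w}$ with $C^+$, we now find $\rH^1(C_{\Phi^w})=0$ and an exact sequence
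\[
0\rightarrow R/a\rightarrow\rH^2(C_{\Phi^w})\rightarrow\rH^2(C^+)\rightarrow0.
\]
Hence ${\rm ord}(D_{\Phi^w})={\rm ord}(a^2t_\Phi)$.
\end{proof}

\subsection{A divisibility for all types}

For the rest of the paper, $\lambda$ is the character with $V_pE=\Ind_K^F\lambda$. Let $\widetilde R$ be the local ring of $\Lambda\dBr{Y}$ at $\lambda$. The Selmer complex of type $\Sigma$ over $\widetilde R$ is represented by a square matrix $\widetilde B\equiv B+YB'$ modulo $Y^2$, with $B$ as in \eqref{eq:min}.

\begin{thm}[Hsieh]\label{thm:hsieh}
$\widetilde\cL_\Sigma$ divides $\det\widetilde B$ in $\widetilde R$.
\end{thm}

\begin{proof}
By \cite[Thm.~2]{HsiehMC}, the Katz $p$-adic $L$-function of type $\Sigma$ divides the characteristic power series of the $\Sigma$-ramified Iwasawa module under the following conditions. First, $p$ is prime to $6$, to $h_K/h_F$, to the discriminant of $F$, and to the order of the branch character. Second, the branch character is unramified at $\bar\Sigma$, and on inertia at $\Sigma$ it is the $a$-th power of the Teichm\"uller character for some $a\not\equiv2$ modulo $p-1$. (See also \cite{BHTY} for the nonvanishing result used in the proof.) By \eqref{eq:H} these conditions hold for $E$, with $a=1$. By duality, the localisation of that Iwasawa module at $\lambda$ is the cokernel of the transpose of $\widetilde B$.
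\end{proof}

When $\sign(E)=-1$ we need one more input.

\begin{thm}[Disegni, Burungale--Disegni]\label{thm:GZ}
Suppose $\sign(E)=-1$, and take $\Phi=\Sigma$ in \S3. Then $\cL'_\Sigma\neq0$, and for deep $\rho$ and all $f'\in\pi$ the cyclotomic $p$-adic height satisfies
\[
\bigl\langle P_\chi(f'),P_\chi(f')^\cc\bigr\rangle=e(\rho)\,\cL'_\Sigma(\nu)\,\cL_\Sigma(\nu^*)\,\beta(f',\chi).
\]
\end{thm}

\begin{proof}
The nonvanishing is \cite[Thm.~B]{BD}; see also \cite{Bur}. The formula is \cite[Thm.~B]{Dis} for the potentially ordinary abelian variety $A$ and the vectors $f'$ and $Jf'$. Here $P_{\chi^{-1}}(Jf')$ equals $P_\chi(f')^\cc$ up to the value of $\chi$ at a fixed element. The Rankin--Selberg $p$-adic $L$-function in \emph{loc.\,cit.} factors, up to a unit, into two Katz $p$-adic $L$-functions \cite{BD}, and the first of these vanishes on $\fX$.
\end{proof}

\begin{thm}\label{thm:div}
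For every type $\Phi$ we have $\delta_\Phi\in R$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:edge} we may take $\Phi=\Sigma$. If $\sign(E)=+1$, put $Y=0$ in Theorem~\ref{thm:hsieh}.

Suppose $\sign(E)=-1$. The map $B':\ker B\to{\rm coker}\,B$ and duality define a pairing $h$ on $\rH^1(C_\Sigma)$. Outside a proper closed set, it specialises at $\nu=\mu\chi$ to a constant multiple of the cyclotomic height pairing \cite[Ch.~11]{NekSC}. The $\mu^\cc$-component of the Kummer class of $y_\chi$ lies in a group isomorphic to $\Sel_\Sigma(\nu^*)$. This group vanishes outside a proper closed set, by Proposition~\ref{prop:edge} applied to $\lambda\theta^2$ in place of $\lambda$. So for deep $\rho$ outside such a set, Theorem~\ref{thm:GZ} and Lemma~\ref{lem:beta} give
\[
h(z_\Sigma,z_\Sigma)(\nu)=e(\rho)\,\cL'_\Sigma(\nu)\,\cL_\Sigma(\nu^*).
\]
By Lemma~\ref{lem:rigid} and \eqref{eq:aux}, it follows that $c_\Sigma^2\,h(g_\Sigma,g_\Sigma)\sim\cL'_\Sigma\neq0$.

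On the other hand, the adjugate of $B$ has rank one. Up to a unit, it is $t_\Sigma$ times the product of the column $g_\Sigma$ and a row generating ${\rm Hom}({\rm coker}\,B,R)$. The coefficient of $Y$ in $\det\widetilde B$ is therefore $t_\Sigma h(g_\Sigma,g_\Sigma)$, up to a unit. Since $\cL_\Sigma=0$, Theorem~\ref{thm:hsieh} shows that $\cL'_\Sigma$ divides this coefficient. Cancelling $h(g_\Sigma,g_\Sigma)$ gives $c_\Sigma^2\mid t_\Sigma$.
\end{proof}

\section{Generalised Kato classes}

\subsection{Definition and a nonvanishing criterion}

Shapiro's lemma identifies $\rH^1(K,\lambda)$ with $\rH^1(F,V_pE)$, and $\Sel_\Sigma(\lambda)$ with $\Sel(F,V_pE)$. For $S\subset P$ write $\Sel_S=\Sel_{\Sigma_S}(\lambda)$. Lemma~\ref{lem:dual} then says that
\begin{equation}\label{eq:ker}
\ker(\res_S)\subset\Sel_S,\quad\textrm{with equality if $\res_S$ is surjective.}
\end{equation}
We shall also use the $p$-parity theorem, which holds for $E$ because $p$ splits in $K_0$ \cite[Thm.~A]{NekPar}:
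\begin{equation}\label{eq:parity}
(-1)^{\dim\Sel(F,V_pE)}=\sign(E).
\end{equation}

\begin{defn}[Generalised Kato classes]
If $\sign(S)=-1$, we put $\kappa_S=z_{\Sigma_S}(\lambda)\in\Sel_S$. If $\sign(T)=+1$, we put $\cL_T(E)=\cL_{\Sigma_T}(\lambda)$.
\end{defn}

The next result shows in particular that, up to a nonzero scalar, $\kappa_S$ does not depend on the choices made in \S3.

\begin{thm}\label{thm:main}
For $S$ of sign $-1$ and $T$ of sign $+1$,
\[
\kappa_S\neq0\iff\dim\Sel_S=1,\qquad\qquad\cL_T(E)\neq0\iff\Sel_T=0.
\]
\end{thm}

\begin{proof}
If $\kappa_S\neq0$, apply Theorem~\ref{thm:koly}. Conversely, suppose $\dim\Sel_S=1$ and put $\Phi=\Sigma_S$. Then $n=1$ in \eqref{eq:min}, and $B=0$ because its kernel has rank one. So $t_\Phi$ is a unit and $g_\Phi$ specialises to a generator of $\Sel_S$. By Theorem~\ref{thm:div}, $c_\Phi$ is a unit, and hence $\kappa_S\neq0$.

If $\Sel_T=0$, then $D_{\Sigma_T}$ is a unit, and by Theorem~\ref{thm:div} so is $\cL_{\Sigma_T}$. Conversely, suppose $\cL_T(E)\neq0$, and write $\Sigma_T=\Phi^w$. By Theorem~\ref{thm:ERL}, $z_\Phi(\lambda)$ is nontrivial at $w$. By Theorem~\ref{thm:koly}, the map $\Sel_\Phi(\lambda)\to\rH^1(K_w,\lambda)$ is then bijective, and Lemma~\ref{lem:dual} gives $\Sel_T=0$.
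\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $r'=\dim\Sel(F,V_pE)$. We have $r'\geq1$. For $\sign(E)=-1$ this is \eqref{eq:parity}, and for $\sign(E)=+1$ it follows from $L(E/F,1)=0$ and Theorem~\ref{thm:main} with $T=\emptyset$.

Suppose $\kappa_S\neq0$. By Theorem~\ref{thm:main} and \eqref{eq:ker}, the kernel of $\res_S$ has dimension at most one, so $r'\leq r$. As $\res_S$ has rank at least $r'-1$, there is $S'\subset S$ with $|S'|=r'-1$ and $\res_{S'}$ surjective. Then $\sign(S')=-1$ by \eqref{eq:parity}, and $\dim\Sel_{S'}=1$ by \eqref{eq:ker}. Hence $\kappa_{S'}\neq0$. If $S$ is minimal, then $S'=S$ and $r'=r$.

Now suppose $r'=r$. If $\kappa_S\neq0$, we have just seen that $\res_S$ has rank at least $r-1$, so it is surjective. If $\res_S$ is surjective, then $\Sel_S=\ker(\res_S)$ is a line, and $\kappa_S$ spans it by Theorem~\ref{thm:main}.
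\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:main} and \eqref{eq:ker},
\begin{equation}\label{eq:impl}
\textrm{$\res_T$ bijective}\quad\Longrightarrow\quad\cL_T(E)\neq0\quad\Longrightarrow\quad\textrm{$\res_T$ injective}.
\end{equation}
If $\res_T$ is injective, then $\res_{T'}$ is bijective for some $T'\subset T$, and $\sign(T')=+1$ by \eqref{eq:parity}. So (i) implies (ii). If $\res_T$ is bijective, then $\res_{T'}$ is not injective for any $T'\subsetneq T$, so (ii) implies (i). In that case, \eqref{eq:ker} and Theorem~\ref{thm:main} show that $\kappa_{T\smallsetminus\{v\}}$ spans $\ker(\res_{T\smallsetminus\{v\}})$. Under $\res_T$ these kernels are the coordinate axes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

The following is a result of six exponentials type, in the spirit of Waldschmidt \cite{Wal}; see \cite[\S5]{BSW} for the general conjecture on the rank of such matrices of logarithms. We give a proof by Laurent's interpolation determinants.

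\begin{prop}\label{prop:trans}
Under the hypothesis of Theorem~\ref{thm:C}, the map $\res_P$ is injective on $E(F)\otimes\Q_p$.
\end{prop}

\begin{proof}
Embed the Galois closure $\widetilde K$ of $K$ in $\Q_p$. The primes in $\Sigma$ correspond to $d$ embeddings $\sigma:K\to\widetilde K$ that agree on $K_0$. Choose $m>r(r-1)$ of them for which the curves $E^\sigma$ are pairwise non-isogenous over $\widetilde K$. Put $G=\prod E^\sigma$, and embed $E(K)$ diagonally in $G(\widetilde K)$. The abelian subvarieties of $G$ defined over $\widetilde K$ are the partial products. So each non-torsion point of $E(K)$ generates a Zariski dense subgroup of $G$.

Suppose that $\res_P$ is not injective on $E(F)\otimes\Q_p$. The group $E(K)$ has rank $2r$, and it is generated up to finite index by $E(F)$ and the complex multiplications. These act on ${\rm Lie}(G/\Q_p)$ by scalars. So the logarithms of $E(K)$ span a subspace of dimension $n$, with $1\leq n\leq r-1$.

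Fix a projective embedding of $G$ with $X_0(0)\neq0$. After rescaling the coordinates, the functions $X_i/X_0$ along this subspace are power series in $\Z_p\dBr{t_1,\dots,t_n}$. Choose a free subgroup $\mathcal{A}\subset E(K)$ of finite index whose points have $t\in(p\Z_p)^n$. Let $\mathcal{A}(U)$ be the set of its elements with coordinates in $[0,U]$ with respect to a fixed basis.

Every proper algebraic subgroup of $G$ meets $\mathcal{A}$ trivially. By Philippon's zero estimate \cite{Phi}, there is therefore $c>0$ such that a form of degree $D=\lfloor cU^{2r/m}\rfloor$ vanishing on $\mathcal{A}(mU)$ vanishes on $G$. Take $Q\asymp D^m\asymp U^{2r}$ monomials of degree $D$ that are linearly independent on $G$, and divide them by $X_0^D$. The matrix of their values on $\mathcal{A}(mU)$ has a nonzero $Q\times Q$ minor $\mathcal{D}\in\widetilde K$.

The points of $\mathcal{A}(mU)$ have logarithmic height $O(U^2)$, so the product formula gives
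\[
{\rm ord}_p(\mathcal{D})\ll Q(DU^2+\log Q).
\]
On the other hand, expand the entries as power series in $t$. Each nonzero term of the determinant involves $Q$ distinct monomials in $n$ variables, so ${\rm ord}_p(\mathcal{D})\gg Q^{1+1/n}$. Letting $U\to\infty$, we obtain $r/n\leq1+r/m$. Thus $m\leq rn/(r-n)\leq r(r-1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The group $\Sha(E/F)[p^\infty]$ is finite if and only if $\dim\Sel(F,V_pE)=r$. By \eqref{eq:impl}, any $T$ with $\cL_T(E)\neq0$ satisfies
\[
r\leq\dim\Sel(F,V_pE)\leq|T|,
\]
so (ii) implies (i). If (i) holds, then $\res_P$ is injective on $\Sel(F,V_pE)$ by Proposition~\ref{prop:trans}. So $\res_T$ is bijective for some $T$ with $|T|=r$, and $\sign(T)=+1$ by \eqref{eq:parity}. Theorem~\ref{thm:B} now gives (ii) and the basis, and the formula for $r$ follows from the inequality above.
\end{proof}

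\end{document}
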